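\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks[3]

\newcommand{\T}{\mathbf{T}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Gauge transformation and critical well-posedness for the intermediate nonlinear Schr\"odinger equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The periodic intermediate nonlinear Schr\"odinger equation is known to be locally well-posed in $H^s$ for $s\geq 1/2$, while its critical space is $L^2$.
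We settle the range $0\leq s<1/2$, at every depth and for both signs of the nonlinearity.
After renormalization by a spatially constant phase, the equation is locally well-posed throughout this range for data of any size.
The original equation is well-posed in the space of $L^2$ functions whose negative frequency part lies in $H^{1/2}$, and no other $L^2$ datum admits a solution which is a limit of smooth ones.
The solutions are global in the defocusing case, and in the focusing case below a mass which is sharp at infinite depth.
The main tool is a family of gauge transformations, one for each large negative frequency.
\end{abstract}

\section{Introduction}

This paper concerns the intermediate nonlinear Schr\"odinger equation (INLS) on $\T=\R/2\pi\Z$:
\begin{equation}\label{inls}
i\partial_tu+\partial_x^2u=\beta u(\mathcal{T}_h-i)\partial_x(|u|^2),\qquad u(0)=\phi .
\end{equation}
Here $\beta\in\R\setminus\{0\}$, $0<h\leq\infty$, and $\mathcal{T}_h$ is the Fourier multiplier with symbol $-i\coth(hk)$ for $k\neq0$ and $0$ for $k=0$.
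Thus $\mathcal{T}_\infty$ is the Hilbert transformation.
The equation is defocusing for $\beta>0$ and focusing for $\beta<0$.
All norms on $\T$ refer to the measure $dx/2\pi$.

Pelinovsky \cite{Pel} derived \eqref{inls} for the envelope of internal waves in a fluid of depth $h$.
At $h=\infty$ it is the continuum Calogero--Moser equation, or Calogero--Sutherland derivative NLS.
Let $D=-i\partial_x$, and let $\Pi$ be the projection onto the frequencies $k\geq0$.
Then \eqref{inls} reads
\begin{equation}\label{inls2}
i\partial_tu+\partial_x^2u=2\beta uD\Pi(|u|^2)+Vu,\qquad \hat V(k)=\sigma_k\widehat{|u|^2}(k),
\end{equation}
where $\sigma_0=0$ and $\sigma_k=\beta|k|(\coth(h|k|)-1)$.
The sequence $\sigma_k$ is real, even and exponentially decaying.

\subsection{Resonance and the divergent phase}

The resonant interactions in $2\beta uD\Pi(|u|^2)$ contribute
\begin{equation}\label{res}
2\beta\Big(\sum_{k<n}(n-k)|\hat u(k)|^2\Big)\hat u(n)
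\end{equation}
to the $n$-th Fourier coefficient.
For $u\in L^2$, the sum in \eqref{res} is finite exactly when
\[ \PP(u):=\sum_{k<0}|k||\hat u(k)|^2 \]
is finite.
We therefore introduce
\[ X:=\{u\in L^2(\T):\PP(u)<\infty\},\qquad \|u\|_X^2:=\|u\|_{L^2}^2+\PP(u). \]
This space contains both $H^{1/2}$ and the Hardy space $L^2_+=\Pi L^2$, but it contains no $H^s$ with $s<1/2$.

Formula \eqref{res} shows two difficulties below $H^{1/2}$.
Outside $X$ the solution should rotate infinitely fast.
Moreover, after $2\beta\PP(u)$ is subtracted, the coefficient of $\hat u(n)$ is still unbounded in $n$, and it depends on the solution through quantities which are not conserved.

\subsection{Previous results on well-posedness}

On the line, de~Moura and Pilod \cite{dMP} obtained local well-posedness for $s>1/2$ with a gauge transformation of the type introduced by Tao \cite{Tao}.
Chapouto, Forlano and Laurens lowered the regularity to $s>1/4$ in \cite{CFL1} and treated the subcritical range in \cite{CFL2}.
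Hadama \cite{Had} handled small data in $L^2(\R)$.
The local smoothing and bilinear smoothing effects available on the line fail on $\T$.

For general periodic data, the best known result is local well-posedness in $H^s(\T)$ for $s\geq1/2$, due to Chapouto, Forlano and Laurens \cite{CFL}.
Their equation agrees with \eqref{inls} after time reversal and may contain an additional term $\gamma|u|^2u$.
They also proved that \eqref{inls} is globally well-posed for $1/2\leq s<1$ when the mass is small, and in $H^1$ without smallness when $\beta>0$.
They state the range $0\leq s<1/2$ as an open problem and identify the resonant interactions as the obstacle.

More is known when $h=\infty$ and $\phi\in L^2_+$, since the flow then preserves the Hardy space.
In that setting Badreddine \cite{Bad} proved global well-posedness in $L^2_+(\T)$ for $\beta\|\phi\|_{L^2}^2>-1$ by an explicit formula; see also \cite{KLV,KMV,Bad2}.
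Chen and Lenzmann \cite{CL} constructed smooth solutions which blow up in finite time for each value of $-\beta\|\phi\|_{L^2}^2$ in $(1,\infty)\setminus\{2\}$.

\subsection{Main results}

For $u\in L^2$, the Lax operator $L_u=D+\beta u\Pi\bar u$ is self-adjoint on the whole space $L^2(\T)$ and has compact resolvent (see Section~\ref{sec:gauge}).
Its eigenvalues, counted with multiplicity, have a unique nondecreasing labelling $(\lambda_n(u))_{n\in\Z}$ such that $\lambda_n(u)-n\to0$ as $n\to-\infty$.
Put
\begin{equation}\label{def:c}
\mu_n(u):=\lambda_n(u)-n,\qquad c(u):=2\sum_{n<0}\mu_n(u).
\end{equation}
We will see that the series converges if and only if $u\in X$.
The renormalized equation is
\begin{equation}\label{rinls}
i\partial_tv+\partial_x^2v=\beta v(\mathcal{T}_h-i)\partial_x(|v|^2)-c(v)v,\qquad v(0)=\phi .
\end{equation}
We call a solution \emph{smooth} if it is continuous in time with values in every $H^k$.
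Smooth solutions of \eqref{inls} and \eqref{rinls} correspond through
\begin{equation}\label{uv}
v(t)=\exp\Big(i\int_0^tc(u(t'))\,dt'\Big)u(t).
\end{equation}
At the regularities considered here the nonlinearity need not be a distribution.
As in \cite{Bad,KLV}, well-posedness means that the solution map for smooth data has a continuous extension, which is necessarily unique.

\begin{thm}\label{thm:lwp}
Let $\beta\neq0$, $0<h\leq\infty$ and $0\leq s<1/2$.
Then \eqref{rinls} is locally well-posed in $H^s(\T)$, with no restriction on the size of the data.
If $s>1/4$, the same holds with $c(v)$ replaced by $2\beta\PP(v)$.
\end{thm}

The next theorem says precisely when the renormalization can be dropped.

\begin{thm}\label{thm:orig}
Let $\beta\neq0$ and $0<h\leq\infty$.
Then \eqref{inls} is locally well-posed in $X$.
If $\phi\in L^2\setminus X$, no sequence of smooth solutions of \eqref{inls} whose data tend to $\phi$ in $L^2$ converges in $C([0,T];\mathcal{D}'(\T))$, however small $T>0$ is.
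\end{thm}

In particular, the condition $s\geq1/2$ in \cite{CFL} is optimal for \eqref{inls} on the Sobolev scale, although only the negative frequencies need this regularity.
Detailed versions of both theorems are given in Theorem~\ref{thm:lwp2} and Corollary~\ref{cor:lwp2}.

\begin{thm}\label{thm:gwp}
The solutions in Theorems~\ref{thm:lwp} and \ref{thm:orig} are global if $\beta\|\phi\|_{L^2}^2>-1$, and hence for all data if $\beta>0$.
If such a solution $v$ has a finite maximal time $T$, then $|v(t)|^2dx/2\pi$ converges weakly as $t\to T$.
The limit has at least one atom, and every atom has mass $1/|\beta|$.
\end{thm}

By \cite{CL}, the constant $-1$ cannot be lowered when $h=\infty$.

\subsection{Outline of the proof of local well-posedness}

Our gauge transformation resembles that of Kishimoto and Tsutsumi \cite{KT} for the kinetic derivative NLS.
At high frequencies of a fixed sign, the Hilbert transformation acts as a scalar.
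They accordingly use a separate gauge factor for each sign.
Each factor removes only the mean-zero part of a coefficient, and the resonant mean is kept in the linear part of the equation, where it turns out to be parabolic.

For \eqref{inls}, the two factors are $1$ at frequency $-\infty$ and $\exp(-i\beta\partial_x^{-1}P_{\neq0}|u|^2)$ at frequency $+\infty$.
The corresponding means are $0$ and $\beta\|u\|_{L^2}^2$.
Two constants cannot account for \eqref{res} below $H^{1/2}$, so we use a separate factor at each frequency $n$.
We solve
\[ Dg_n+\beta u\Pi_n(\bar ug_n)=\mu_ng_n, \]
where $\Pi_n$ projects onto $k\geq-n$ and the constant $\mu_n$ is left over in order to make $g_n$ periodic.
The formal cases $n=\pm\infty$ give the two factors above, and $\mu_n$ is the number in \eqref{def:c}.
For $n\ll-1$, we prove that the map $u\mapsto\bar g_nu$ is injective on a given compact subset of $L^2$.
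We also prove that the angles between consecutive factors $g_{n-1}$ and $g_n$ are summable.

Next we conjugate $e^{ix}$ and $L_{u(t)}$ by the linear propagator associated with a smooth solution.
The resulting operators satisfy a closed system, which can be solved globally for every $\phi\in L^2$.
A commutation relation for this system controls concentration of mass and gives compactness of families of solutions.
The system also determines the gauge transform of $u(t)$ up to one scalar phase.
We compute this phase by passing from frequency $-\infty$ to frequency $n$ one step at a time.
By the summability above, its only part which is not continuous on $L^2$ is $\int c(u)\,dt$.

\subsection{Related results and open problems}

The Lax pair at $h=\infty$ comes from \cite{GL,Bad,KLV} in the Hardy space and from \cite{CFL1,CFL} outside it.
Conjugating the shift by the Lax propagator is G\'erard's method for explicit formulas \cite{Ger}, adapted to $L^2_+(\T)$ in \cite{Bad}; its finite-dimensional ancestor is the projection method \cite{OP}.
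Overlaps of consecutive eigenfunctions were used by G\'erard and Kappeler \cite{GK} for the Benjamin--Ono equation, and later in \cite{Bad2}.
The connection between Lax eigenfunctions and Tao's gauge is due to G\'erard, Kappeler and Topalov \cite{GKT}.
Finite depth is treated as a smoothing perturbation in \cite{GaL,CFL}.
For $h=\infty$ and smooth Hardy data, \cite{CL} contains a spectral characterization of the lifespan, as well as quantization of the concentrated mass for finite-gap data.
Non-existence caused by an infinite phase was found by Guo and Oh \cite{GO} for the cubic NLS and by Chapouto \cite{Cha} for the complex modified KdV equation.

Our proof uses the decay of $\sigma_k$, and it does not cover the additional term $\gamma|u|^2u$ allowed in \cite{CFL}.
We also do not determine the sharp mass threshold for $h<\infty$.

\subsection{Notation and plan of the paper}

We write $\ip fg=\int f\bar g\,dx/2\pi$, $e_k=e^{ikx}$ and $\hat f(k)=\ip f{e_k}$.
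The symbol $\|\cdot\|$ stands for the $L^2$ norm or the operator norm on $L^2$, and $P_{\neq0}$ removes the mean.
Functions are identified with multiplication operators, and $S$ is multiplication by $e^{ix}$, so that $\Pi_n=S^{-n}\Pi S^n$.
Constants may depend on $\beta$, $h$ and the compact set under consideration.

We use standard facts on norm resolvent convergence and Riesz projections \cite{Kato}.
If $T_a$ is a norm resolvent continuous family of self-adjoint operators and $\psi_a$ is a continuous family of vectors, both indexed by a compact metric space, then
\begin{equation}\label{dini}
\lim_{\Lambda\to\infty}\sup_a\|\mathbf{1}_{\{|T_a|>\Lambda\}}\psi_a\|=0.
\end{equation}
Indeed, Dini's theorem applies to $\ip{T_a^2(T_a^2+\Lambda^2)^{-1}\psi_a}{\psi_a}$.

Section~\ref{sec:gauge} constructs the gauge transformation.
Section~\ref{sec:lwp} proves Theorems~\ref{thm:lwp} and \ref{thm:orig}, and Section~\ref{sec:global} proves Theorem~\ref{thm:gwp}.
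The algebraic identities for regular solutions are checked in Appendix~\ref{sec:app}.

\section{Gauge transformation}\label{sec:gauge}

Let $u\in L^2$.
We define $L_uf=Df+\beta u\Pi(\bar uf)$ on the set of $f\in W^{1,1}(\T)$ for which this $L^1$ function belongs to $L^2$.
Integration by parts shows that $L_u$ is symmetric.
Its domain is $H^1$ if $u$ is bounded.
Set
\[ L_{u,n}:=S^{-n}L_uS^n-n=D+\beta u\Pi_n\bar u . \]
For $z\notin\Z$, the operator $R_z=(D-z)^{-1}$ is convolution with the bounded function
\begin{equation}\label{green}
\Gamma_z(x)=\frac{2\pi i\,e^{izx}}{1-e^{2\pi iz}},\qquad 0<x<2\pi .
\end{equation}
Hence $R_zu$, $\bar uR_z$ and $K_z:=\bar uR_zu$ are Hilbert--Schmidt operators depending continuously on $u\in L^2$.
By dominated convergence, $\|K_{\pm i\kappa}\|_{\rm HS}\to0$ as $\kappa\to\infty$.
When $|\beta|\|K_z\|\leq1/2$, substitution shows that
\begin{equation}\label{resolv}
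R_z-\beta R_zu\Pi_n(1+\beta\Pi_nK_z\Pi_n)^{-1}\Pi_n\bar uR_z
\end{equation}
is a right inverse of $L_{u,n}-z$.
It follows that $L_u$ is self-adjoint, has compact resolvent, and is norm resolvent continuous in $u\in L^2$.

As $n\to-\infty$ we have $\Pi_n\to0$ strongly.
By \eqref{resolv}, $L_{u,n}\to D$ in the norm resolvent sense, uniformly for $u$ in compact sets.
As $n\to+\infty$ the limit is $D+\beta|u|^2$, whose spectrum is $\Z+\beta\|u\|^2$.
Thus the spectrum of $L_u$ is unbounded above, and far to the left it consists of one simple eigenvalue near each integer.
This justifies the labelling in \eqref{def:c} and shows that each $\lambda_n$ is continuous on $L^2$.

Since $\Pi-S\Pi S^{-1}$ is the projection onto constants, $S^{\pm1}$ preserve the domain of $L_u$ and
\begin{equation}\label{comm}
S(L_u+1)S^{-1}=L_u-\beta\ip\cdot uu .
\end{equation}
Iteration gives
\begin{equation}\label{commk}
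[L_u,S^k]=kS^k+\beta\sum_{j=0}^{k-1}\ip{S^{k-j}\,\cdot\,}{u}S^ju,\qquad k\geq1 .
\end{equation}

For the rest of this section, fix a compact set $\K\subset L^2$ which is invariant under multiplication by unimodular constants.
Note that $L_u$ and $V$ are unchanged by such multiplication.
Let
\[ \tau_n(u):=\|\Pi_n\bar u\|^2=\sum_{k\leq n}|\hat u(k)|^2,\qquad\text{so that}\quad\sum_{n<0}\tau_n(u)=\PP(u). \]

\begin{lem}\label{lem:g}
There is $N=N(\K)\geq1$ such that the following hold for $u\in\K$ and $n\leq-N$.
\begin{enumerate}
\item[(i)] The eigenvalue $\lambda_n$ is simple, it is the only one in $[n-\frac34,n+\frac34]$, and $|\mu_n|\leq\frac18$.
\item[(ii)] There is a unique normalized eigenfunction $f_n=e_ng_n$ with $\ip{g_n}1>0$.
The map $u\mapsto g_n$ is continuous from $\K$ to $L^\infty$.
Moreover, $\|g_n-1\|_{L^\infty}\leq\frac14$, and this norm tends to zero uniformly on $\K$ as $n\to-\infty$.
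\item[(iii)] $\frac12\tau_n\leq\mu_n/\beta\leq\frac32\tau_n$.
\end{enumerate}
In particular, the series defining $c(u)$ converges exactly when $u\in X$, and $c$ is continuous on $X$.
\end{lem}

\begin{proof}
The uniform convergence $L_{u,n}\to D$ gives (i), as well as (ii) with $L^2$ in place of $L^\infty$.
For $|\mu|\leq1/2$, put $R^\perp_\mu=(D-\mu)^{-1}P_{\neq0}$ and $K_\mu^\perp=\bar uR_\mu^\perp u$.
The kernel of $R_\mu^\perp$ is the sum of a sawtooth function and an absolutely convergent series, and it is continuous in $\mu$ with values in $L^\infty$.
So $K^\perp_\mu$ ranges over a compact set of Hilbert--Schmidt operators.
After increasing $N$, we have
\[ \varepsilon_n(u):=|\beta|\sup_{|\mu|\leq1/2}\|\Pi_nK_\mu^\perp\Pi_n\|\leq\tfrac14 . \]
Let $a=\ip{g_n}1$ and $w=\Pi_n(\bar ug_n)$.
The mean and the mean-zero part of $(D-\mu_n)g_n=-\beta uw$ give
\[ \mu_na=\beta\ip w{\Pi_n\bar u},\qquad g_n=a-\beta R^\perp_{\mu_n}(uw). \]
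The second identity implies $w=a(1+\beta\Pi_nK^\perp_{\mu_n}\Pi_n)^{-1}\Pi_n\bar u$.
Since $R_\mu^\perp$ maps $L^1$ to $L^\infty$ and $\tau_n\to0$ uniformly, (ii) follows.
The first identity now yields
\begin{equation}\label{mutau}
|\mu_n/\beta-\tau_n|\leq2\varepsilon_n\tau_n ,
\end{equation}
which proves (iii).
The last assertion follows because $\sum_{n<0}\tau_n$ converges uniformly on compact subsets of $X$.
\end{proof}

We define the gauge transformation on $\K$ by
\begin{equation}\label{def:G}
\mathcal{G}(u):=\overline{f_{-N}(u)}\,u=e^{iNx}\,\overline{g_{-N}(u)}\,u .
\end{equation}

\begin{lem}\label{lem:inj}
The map $\mathcal{G}:\K\to L^2$ is continuous and injective, and $\mathcal{G}(e^{i\theta}u)=e^{i\theta}\mathcal{G}(u)$ for $\theta\in\R$.
\end{lem}

\begin{proof}
Only injectivity needs proof.
Let $y=\mathcal{G}(u)$ and $Y=\beta y\,\Pi(\bar y)\in L^1$, and drop the index $-N$.
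Multiplying $L_uf=\lambda f$ by $\bar f$, we find $\bar gDg-\mu|g|^2=-Y$.
Since $|g-1|\leq1/4$, we can write $g=re^{i\vartheta}$ with real periodic $r,\vartheta\in W^{1,1}$ and $r>0$.
Then
\[ (r^2)_x=2\,\mathrm{Im}\,Y,\qquad\vartheta_x=\mu-r^{-2}\,\mathrm{Re}\,Y . \]
The first equation and $\|r\|=1$ determine $r$ from $y$.
Periodicity of $\vartheta$ determines $\mu$, and then $\ip g1>0$ determines $e^{i\vartheta}$.
Hence $y$ determines $f$, and $u=y/\bar f$.
\end{proof}

To compare consecutive gauge factors, define for $n\leq-N$
\[ a_n:=\ip{Sf_{n-1}}{f_n}=\ip{g_{n-1}}{g_n},\qquad d_n:=(1-|a_n|^2)^{1/2}. \]
We have $\mathrm{Re}\,a_n\geq7/8$, and $\arg a_n$ denotes the principal value.
The number $d_n$ is the distance from $Sf_{n-1}$ to $\mathbf{C}f_n$, and also the distance from $f_n$ to $\mathbf{C}Sf_{n-1}$.

\begin{lem}\label{lem:sum}
The following series converge uniformly on $\K$:
\[ \sum_{n\leq-N}d_n,\qquad\sum_{n\leq-N}|\arg a_n|,\qquad\sum_{n\leq-N}|\ip{V_xf_n}{f_n}| . \]
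\end{lem}

\begin{proof}
By \eqref{comm},
\[ (L_u-\lambda_{n-1}-1)Sf_{n-1}=\beta\ip{f_{n-1}}{S^{-1}u}u . \]
The point $\lambda_{n-1}+1$ is within $1/8$ of $n$, and it is at distance at least $1/2$ from every eigenvalue other than $\lambda_n$.
Projecting onto $f_n^\perp$, we obtain
\[ d_n\lesssim|\ip{f_{n-1}}{S^{-1}u}|\,\|(L_u-n-i)^{-1}u\| . \]
The spectral theorem gives $\sum_{n\in\Z}\|(L_u-n-i)^{-1}u\|^2\lesssim\|u\|^2$.
By the Cauchy--Schwarz and Bessel inequalities, for $N'\geq N$,
\[ \sum_{n\leq-N'}d_n\lesssim\|\mathbf{1}_{\{|L_u|>N'\}}S^{-1}u\| . \]
This tends to zero uniformly by \eqref{dini}.
Taking the imaginary part of the mean of $g_{n-1}-a_ng_n$ gives $|\mathrm{Im}\,a_n|\ip{g_n}1\leq d_n$.
Thus $|\arg a_n|\lesssim d_n$.

Finally, $\ip{[L_u,S^k]f_n}{f_n}=0$, so \eqref{commk} and Bessel's inequality imply
\[ \sum_{n\leq-N'}|\ip{S^{\pm k}f_n}{f_n}|\leq|\beta|\max_{|j|\leq k}\|\mathbf{1}_{\{|L_u|>N'-1\}}S^ju\|^2,\qquad k\geq1 . \]
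The right-hand side is at most $|\beta|\|u\|^2$, and for fixed $k$ it tends to zero uniformly on $\K$.
Since $|\widehat{V_x}(k)|\leq|k\sigma_k|\|u\|^2$, summation in $k$ finishes the proof.
\end{proof}

\section{Local well-posedness}\label{sec:lwp}

We prove the following precise forms of Theorems~\ref{thm:lwp} and \ref{thm:orig}.

\begin{thm}\label{thm:lwp2}
There are an open set $\OO\subset\R\times L^2$ and a continuous map $\Phi:\OO\to L^2$ with these properties.
\begin{itemize}
\item For each $\phi\in L^2$, the set $I(\phi)=\{t:(t,\phi)\in\OO\}$ is an interval containing $0$, and $\|\Phi(t,\phi)\|=\|\phi\|$.
\item If $\phi$ is smooth, then $\Phi(\cdot,\phi)$ on $I(\phi)$ is the maximal smooth solution of \eqref{rinls}.
\item For $0\leq s<1/2$, $\Phi$ is continuous from $\OO\cap(\R\times H^s)$ to $H^s$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:lwp2}
\begin{enumerate}
\item[(i)] The smooth solution map of \eqref{inls} extends to a continuous map from $\OO\cap(\R\times X)$ to $X$.
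\item[(ii)] Let $\phi\in L^2\setminus X$, and let $J\subset I(\phi)$ be a compact interval containing $0$.
If smooth $\phi_j$ tend to $\phi$ in $L^2$, the corresponding solutions of \eqref{inls} tend to zero weakly in $L^2(J\times\T)$.
\item[(iii)] Let $1/4<s<1/2$.
The smooth solution map of \eqref{rinls} with $2\beta\PP$ in place of $c$ extends to a continuous map from $\OO\cap(\R\times H^s)$ to $H^s$.
\end{enumerate}
\end{cor}

Two known results will be used.
The first is a special case of \cite[Theorem~1.1]{CFL}: for $k\geq1$ and $\phi\in H^k$, \eqref{inls} has a unique solution in $C([-T,T];H^k)$, where $T>0$ depends on $\phi$ only through $\|\phi\|_{H^k}$.
The second is Kato's theorem \cite{Kato53}.
Let $H(t)$ be self-adjoint operators with a common domain $\mathcal{E}$, such that $H(t)f$ is $C^1$ in $t$ for each $f\in\mathcal{E}$.
Then there is a unitary family $U(t)$ with $U(0)=1$ and $U(t)\mathcal{E}=\mathcal{E}$, such that $U(t)f$ is a $C^1$ solution of $i\partial_tU(t)f=H(t)U(t)f$ for $f\in\mathcal{E}$.

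\subsection{Formulation as a system for operators}

Let $u\in C(J;H^4)$ solve \eqref{inls} on an interval $J\ni0$, and put
\[ A(t):=D^2+2\beta uD\Pi\bar u+V . \]
This is a symmetric first-order perturbation of $D^2$, so it is self-adjoint on $H^2$.
Let $U(t)$ be its propagator.
By \eqref{inls2}, $u(t)=U(t)\phi$.
In Appendix~\ref{sec:app} we verify that
\begin{equation}\label{lax}
\partial_tL_u=-i[A,L_u]-V_x,\qquad[A,S]=S(2L_u+1).
\end{equation}
Define
\begin{equation}\label{ZL}
Z(t):=U(t)^*SU(t),\qquad L(t):=U(t)^*L_{u(t)}U(t).
\end{equation}
Testing against elements of $H^2$, we obtain $L'=F(Z)$ and $Z'=iZ(2L+1)$, where
\[ F(Z):=-\sum_{k\in\Z}ik\sigma_k\ip{Z^{-k}\phi}{\phi}Z^k . \]
Indeed, $F(Z(t))=-U(t)^*V_xU(t)$.
Since $H^2$ is a core for $L_\phi$ and $L(t)$, it follows that $L(t)=L_\phi+B(t)$ and
\begin{equation}\label{sys}
\begin{aligned}
B(t)&=\int_0^tF(Z(t'))\,dt',\\
Z(t)&=Se^{it(2L_\phi+1)}+2i\int_0^tZ(t')B(t')e^{i(t-t')(2L_\phi+1)}\,dt' .
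\end{aligned}
\end{equation}
The integrals are taken in the strong sense.
This system is meaningful for every $\phi\in L^2$.

\begin{prop}\label{prop:sys}
For each $\phi\in L^2$, \eqref{sys} has a strongly continuous solution on $\R$ with $Z(t)$ unitary, unique on every interval containing $0$.
The operators $Z$ and $B$ are jointly strongly continuous in $(t,\phi)\in\R\times L^2$.
The operator $L(t):=L_\phi+B(t)$ is self-adjoint and jointly norm resolvent continuous, and
\begin{equation}\label{commZ}
Z(t)(L(t)+1)Z(t)^{-1}=L(t)-\beta\ip\cdot\phi\phi .
\end{equation}
\end{prop}

\begin{proof}
For unitary $Z_1,Z_2$, the operator $F(Z_1)$ is self-adjoint.
Since $\sum k^2|\sigma_k|<\infty$,
\[ \|F(Z_1)\|\leq C\|\phi\|^2,\qquad\|F(Z_1)-F(Z_2)\|\leq C\|\phi\|^2\|Z_1-Z_2\| . \]
Given a strongly continuous family $B(t)$ of bounded self-adjoint operators, the second equation in \eqref{sys} has the unique solution $Z(t)=SW(t)^*$.
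Here $W(t)$ is the unitary propagator of $2L_\phi+1+2B(t)$, given by the Dyson series.
For two such families, Duhamel's formula gives
\[ \|Z_1(t)-Z_2(t)\|\leq2\Big|\int_0^t\|B_1(t')-B_2(t')\|\,dt'\Big| . \]
We iterate the two equations, starting from $B=0$.
Consecutive iterates for $Z$ differ in norm by at most $2(2C\|\phi\|^2t^2)^m/(2m)!$ at the $m$-th step.
This proves existence, and the same estimates prove uniqueness.

The group $e^{itL_\phi}$ is jointly strongly continuous in $(t,\phi)$, and therefore so is each iterate.
The iterates converge in norm uniformly on bounded sets of $(t,\phi)$, so $Z$ and $B$ are jointly strongly continuous.
Since $(L_\phi-z)^{-1}$ is compact and norm continuous, $B(t)(L_\phi-z)^{-1}$ is norm continuous.
Taking $\mathrm{Im}\,z$ large gives the norm resolvent continuity of $L(t)$.

As $B$ is strongly $C^1$, Kato's theorem applies to $W(t)$.
For $f,g$ in the domain of $L_\phi$, we get
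\[ \frac d{dt}\ip{L(t)W(t)f}{W(t)g}=\ip{F(Z(t))W(t)f}{W(t)g}. \]
Because $F(Z)$ commutes with $Z=SW^*$, this implies
\[ Z(t)L(t)Z(t)^{-1}=SL_\phi S^{-1}+\int_0^tZF(Z)Z^{-1}\,dt'=SL_\phi S^{-1}+B(t). \]
Now \eqref{commZ} follows from \eqref{comm}.
\end{proof}

\subsection{Non-concentration of mass}

Let $\nu=\nu(t,\phi)$ be the spectral measure of $Z(t)$ at the vector $\phi$.
It is the positive measure on $\T$ with moments
\[ m_k(t,\phi):=\int e^{ikx}\,d\nu=\ip{Z(t)^k\phi}\phi . \]
It has total mass $\|\phi\|^2$ and depends weakly continuously on $(t,\phi)$.
For an $H^4$ solution, \eqref{ZL} shows that $d\nu=|u(t)|^2dx/2\pi$.
Set
\[ \Omega:=\{(t,\phi)\in\R\times L^2:\nu(t,\phi)\text{ has no atom}\}. \]
Since $Z(0)=S$, this set contains $\{0\}\times L^2$.

\begin{lem}\label{lem:open}
As $k\to+\infty$,
\begin{equation}\label{delta}
\delta_k:=m_k+\frac\beta k\sum_{j=1}^{k-1}m_jm_{k-j}\to0
\end{equation}
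uniformly on compact subsets of $\R\times L^2$.
The set $\Omega$ is open, and $m_k\to0$ uniformly on compact subsets of $\Omega$.
\end{lem}

\begin{proof}
Let $\CC\subset\R\times L^2$ be compact.
By \eqref{commZ}, the identity \eqref{commk} holds with $(L(t),Z(t),\phi)$ in place of $(L_u,S,u)$.
Call its right-hand side $C_k$.
Then $\|C_k\|\lesssim k$ and $\ip{C_k\phi}\phi=k\delta_k+\beta m_0m_k$.
For $\phi_\Lambda=\mathbf{1}_{\{|L(t)|\leq\Lambda\}}\phi$, the commutator form gives $|\ip{C_k\phi_\Lambda}{\phi_\Lambda}|\leq2\Lambda\|\phi\|^2$.
Therefore
\[ |\delta_k|\lesssim\frac{1+\Lambda}k+\|\phi-\phi_\Lambda\| \]
on $\CC$, and \eqref{delta} follows from \eqref{dini}.

By the Cauchy--Schwarz inequality,
\begin{equation}\label{boot}
|m_k|\leq|\delta_k|+\frac{|\beta|}k\sum_{j=1}^{k-1}|m_j|^2 .
\end{equation}
Recall Wiener's theorem: $k^{-1}\sum_{j=1}^k|m_j|^2$ tends to the sum of the squared masses of the atoms of $\nu$.
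Fix a point of $\CC\cap\Omega$, and let $\eta=1/(2|\beta|)$.
Choose $k_0$ so that $|\delta_k|\leq\eta/2$ on $\CC$ for $k>k_0$, and so that
\[ \sum_{j=1}^{k_0}|m_j|^2<k_0\eta^2 \]
at the given point.
The last inequality persists on a relative neighborhood $\mathcal{U}\subset\CC$.
Induction in \eqref{boot} gives $|m_k|\leq\eta$ on $\mathcal{U}$ for all $k>k_0$.
Hence $\ell:=\limsup_k\sup_{\mathcal{U}}|m_k|$ is at most $\eta$.
Using \eqref{boot} again, we get $\ell\leq|\beta|\ell^2\leq\ell/2$, so $\ell=0$.
In particular, $\mathcal{U}\subset\Omega$.

Applying this to a convergent sequence together with its limit shows that $\Omega$ is open.
When $\CC\subset\Omega$, a finite covering gives the uniform convergence.
\end{proof}

We define $I(\phi)$ as the connected component of $0$ in $\{t:(t,\phi)\in\Omega\}$.
The set $\OO:=\{(t,\phi):t\in I(\phi)\}$ is then open.

\subsection{A priori bounds}

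For a self-adjoint operator $T$ and $j\geq0$, let $E_j(T)$ be its spectral projection onto $\{2^j\leq1+|\lambda|<2^{j+1}\}$.

\begin{prop}\label{prop:apriori}
Let $\CC\subset\Omega$ be compact and $0<\theta<1/2$.
Suppose that $u\in C(J;H^4)$ solves \eqref{inls}, that $t\in J$, and that $(t,\phi)\in\CC$.
Then
\begin{align}
\|(L_{u(t)}-i\kappa)^{-1}\|_{L^2\to L^\infty}&\lesssim_{\CC}\kappa^{-1/2}\qquad(\kappa\geq1),\label{Linf}\\
\|E_j(D)u(t)\|&\lesssim_{\CC,\theta}\sum_{l\geq0}2^{-\theta|j-l|}\|E_l(D)\phi\| .\label{env}
\end{align}
If in addition $\phi$ ranges over a compact subset of $H^s$, $0\leq s<1/2$, these values $u(t)$ form a precompact subset of $H^s$.
\end{prop}

\begin{proof}
We may assume that $(t,\phi)\in\CC$ implies $(0,\phi)\in\CC$.
By \eqref{green}, $|\Gamma_{i\kappa}(x)|^2\lesssim\sum_{l\in\Z}e^{-2\kappa|x+2\pi l|}$ for $\kappa\geq1$.
Expanding the right-hand side in a Fourier series, we obtain for $u=u(t)$
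\[ \|\bar uR_{i\kappa}u\|_{\rm HS}^2\lesssim\sum_{k\in\Z}\frac{\kappa}{\kappa^2+k^2}|m_k(t,\phi)|^2 . \]
By Lemma~\ref{lem:open}, this tends to zero uniformly on $\CC$ as $\kappa\to\infty$.
Thus \eqref{resolv} applies for $\kappa\geq\kappa_0(\CC)$.
The bounds $\|R_{i\kappa}\|_{L^2\to L^\infty}\lesssim\kappa^{-1/2}$ and $\|R_{i\kappa}\|_{L^1\to L^\infty}\lesssim1$ give \eqref{Linf} for these $\kappa$.
The resolvent identity covers $1\leq\kappa\leq\kappa_0$.

Let $(T,T')$ be $(D,L_{u(t)})$ or $(L_{u(t)},D)$.
By \eqref{Linf} and duality, the projections $E_j$ of both operators have norm $O(2^{j/2})$ from $L^2$ to $L^\infty$ and from $L^1$ to $L^2$.
Also, $\|T-T'\|_{L^\infty\to L^1}\leq|\beta|\|\phi\|^2$.
For $j>l$ it follows that
\[ \|E_j(T)E_l(T')\|\lesssim2^{-j}\big\|E_j(T)\big(T'+(T-T')\big)E_l(T')\big\|\lesssim2^{-j}\big(2^l+2^{(j+l)/2}\big). \]
Taking adjoints, we conclude that $\|E_j(T)E_l(T')\|\lesssim2^{-|j-l|/2}$ for all $j,l$.
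This holds at time $0$ as well.
The same computation applies to the pair $L_\phi,L(t)$, whose difference is bounded on $L^2$.
Finally, \eqref{ZL} gives $\|E_j(L_{u(t)})u(t)\|=\|E_j(L(t))\phi\|$.
We now pass successively from $D$ to $L_{u(t)}$, from $L(t)$ to $L_\phi$, and from $L_\phi$ to $D$.
This proves \eqref{env}, because the threefold convolution of $2^{-|j|/2}$ is $O(2^{-\theta|j|})$.

For the last assertion choose $\theta>s$.
Convolution with $2^{-(\theta-s)|j|}$ is bounded on $\ell^2$, so it maps compact sets to compact sets.
By \eqref{env}, the functions $u(t)$ are therefore bounded in $H^s$ and have uniformly small high frequency tails.
\end{proof}

\begin{cor}\label{cor:smooth}
For smooth $\phi$, the maximal smooth solution of \eqref{inls} is defined exactly on $I(\phi)$.
\end{cor}

\begin{proof}
While an $H^4$ solution exists, $\nu$ has no atom, so its interval of existence lies in $I(\phi)$.
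Conversely, fix a compact interval $J$ with $0\in J\subset I(\phi)$.
The following bounds are uniform on the part of $J$ where the solution exists in $H^4$.
The quantity $\|L_uu\|=\|L(t)\phi\|$ is bounded, so $\|u\|_{L^\infty}$ is bounded by \eqref{Linf}.
Hence $\|Du\|\leq\|L_uu\|+|\beta|\|u\|_{L^\infty}^2\|u\|$ is bounded.

Let $k\geq2$, and suppose that $u$ is also continuous in $H^k$.
Then $y_l:=L(t)^l\phi=U(t)^*L_u^lu$ satisfies
\[ y_l'=-U(t)^*\sum_{j=0}^{l-1}L_u^jV_xL_u^{l-1-j}u,\qquad1\leq l\leq k . \]
This follows by induction on $l$, by differentiating $\ip{y_l}\psi=\ip{y_{l-1}}{L(t)\psi}$ for $\psi\in H^1$.
The operator $u\Pi\bar u$ is bounded on $H^j$ for $0\leq j\leq k-1$, with norm $O(\|u\|_{H^{k-1}}^2)$.
Consequently, both $\|y_k'\|$ and $\|L_u^ku-D^ku\|$ are bounded in terms of $\|u\|_{H^{k-1}}$.
A bound in $H^{k-1}$ thus implies a bound in $H^k$.
By the local theory quoted above, the solution extends to $J$, first in $H^4$ and then successively in every $H^k$.
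\end{proof}

\subsection{Evolution of the gauge transform}

Let $u$ be a smooth solution of \eqref{inls} on a compact interval $J\ni0$, with values in a set $\K$ as in Section~\ref{sec:gauge}.
For $n\leq-N$, the function $f_n=f_n(u(t))$ is smooth in $x$ and belongs to $C^1(J;H^1)$, as one sees from the Riesz projection.
Let $\mathcal{R}_n$ be the reduced resolvent, equal to $(L_u-\lambda_n)^{-1}$ on $f_n^\perp$ and to zero on $f_n$.
It satisfies $\|\mathcal{R}_n\|\leq2$ and
\begin{equation}\label{red}
\mathcal{R}_n=\frac1{2\pi i}\oint_{|z-n|=1/2}(L_u-z)^{-1}\frac{dz}{z-\lambda_n}.
\end{equation}
Put $\nabla=\partial_t+iA$.
Applying $\nabla$ to $L_uf_n=\lambda_nf_n$ and using \eqref{lax}, we get $(L_u-\lambda_n)\nabla f_n=(V_x+\lambda_n')f_n$.
Therefore
\begin{equation}\label{fn}
\mu_n'=-\ip{V_xf_n}{f_n},\qquad\nabla f_n=i\omega_nf_n+q_n,\qquad q_n:=\mathcal{R}_nV_xf_n .
\end{equation}
The scalar $\omega_n(t)$ is real because $\|f_n\|=1$.
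Define
\[ \chi(t):=\int_0^t\omega_{-N}(t')\,dt' . \]

\begin{lem}\label{lem:formula}
Let $\mathcal{R}(t)$ be the reduced resolvent of $L(t)$ at its eigenvalue near $-N$, and let $p$ solve
\begin{equation}\label{ode}
p'=-\mathcal{R}(t)F(Z(t))p,\qquad p(0)=f_{-N}(\phi).
\end{equation}
Then
\begin{equation}\label{formula}
\big\langle\mathcal{G}(e^{i\chi(t)}u(t)),e_k\big\rangle=\ip\phi{Z(t)^kp(t)},\qquad k\in\Z .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{ZL} and \eqref{fn}, the solution of \eqref{ode} is $p=e^{-i\chi}U^*f_{-N}$.
Hence $\ip\phi{Z^kp}=\ip u{S^kUp}=e^{i\chi}\ip{\overline{f_{-N}}\,u}{e_k}$.
\end{proof}

The next proposition isolates the singular part of $\chi$.

\begin{prop}\label{prop:phase}
There are continuous functions $b,\Theta:\K\to\R$, invariant under multiplication by unimodular constants, such that every solution as above satisfies
\begin{equation}\label{phase}
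\chi(t)=\int_0^t\big[c(u(t'))+b(u(t'))\big]\,dt'-\Theta(u(t))+\Theta(\phi).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{lax}, $\nabla(Sf_{n-1})=S\nabla f_{n-1}+i(2\lambda_{n-1}+1)Sf_{n-1}$.
Since $A$ is symmetric, \eqref{fn} yields
\[ a_n'=i(\omega_{n-1}+2\lambda_{n-1}+1-\omega_n)a_n+\ip{Sq_{n-1}}{f_n}+\ip{Sf_{n-1}}{q_n}. \]
Divide by $a_n$ and take the imaginary part.
With $\eta_n:=\omega_n-n^2$, the result is
\begin{gather}
\eta_n-\eta_{n-1}=2\mu_{n-1}+r_n-(\arg a_n)',\label{tele}\\
r_n:=\mathrm{Im}\,\frac{\ip{Sq_{n-1}}{f_n}+\ip{Sf_{n-1}}{q_n}}{a_n}.\notag
\end{gather}
The quantities $q_n$ and $r_n$ are defined for all $u\in\K$ and are continuous there, by \eqref{red}.
The norms $\|q_n\|$ are uniformly bounded.
Since $q_n\perp f_n$ and $Sq_{n-1}\perp Sf_{n-1}$, we have $|r_n|\lesssim d_n$.
By Lemma~\ref{lem:sum}, the functions
\[ \Theta:=\sum_{n\leq-N}\arg a_n,\qquad b:=N^2-2\sum_{n=-N}^{-1}\mu_n+\sum_{n\leq-N}r_n \]
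are continuous on $\K$.
They depend only on $L_u$ and $V$, so they have the required invariance.

We claim that, for a fixed smooth solution, $\eta_n\to0$ uniformly on $J$ as $n\to-\infty$.
Pair the second equation in \eqref{fn} with $e_n$ and take the imaginary part.
Since $\ip{f_n}{e_n}=\ip{g_n}1$ is real, we get
\[ \eta_n\ip{g_n}1=\mathrm{Re}\,\ip{g_n}V+2\beta\,\mathrm{Re}\,\ip{f_n}{uD\Pi(\bar ue_n)}-\mathrm{Im}\,\ip{q_n}{e_n-f_n}. \]
The first and third terms on the right tend to zero because $g_n\to1$ and $V$ has mean zero.
The second tends to zero because $\|D\Pi(\bar ue_n)\|^2\leq\sum_{k\leq n}k^2|\hat u(k)|^2$.
This proves the claim.

Now sum \eqref{tele} over $m<n\leq-N$, integrate in time, and let $m\to-\infty$.
The series $\sum\mu_n(u(t))$ converges uniformly on $J$ by Lemma~\ref{lem:g}~(iii), so we obtain \eqref{phase}.
\end{proof}

\subsection{Proof of local well-posedness}

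\begin{proof}[Proof of Theorem~\ref{thm:lwp2}]
Let $\phi\in L^2$, let $J$ be a compact interval with $0\in J\subset I(\phi)$, and let $\phi_j$ be smooth functions converging to $\phi$ in $L^2$.

\medskip
\textbf{Step 1}: A common gauge transformation.
Since $\Omega$ is open, we may assume that the compact set $J\times(\{\phi_j\}_j\cup\{\phi\})$ lies in $\Omega$.
By Corollary~\ref{cor:smooth}, the smooth solutions $u_j$ of \eqref{inls} exist on $J$.
By Proposition~\ref{prop:apriori}, the closure $\K$ of
\[ \{e^{i\theta}u_j(t):\theta\in\R,\ t\in J,\ j\geq1\} \]
is compact in $L^2$.
Fix $N$ and $\mathcal{G}$ for this set.
We mark the objects associated with $u_j$ by the index $j$.

\medskip
\textbf{Step 2}: Convergence of the gauge transforms.
By Proposition~\ref{prop:sys}, $L_j(t)\to L(t)$ in the norm resolvent sense for $t\in J$.
Hence $L(t)$ has exactly one eigenvalue in $(-N-\frac34,-N+\frac34)$, and it is simple and within $1/8$ of $-N$.
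By \eqref{red}, $\mathcal{R}(t)$ is norm continuous and $\mathcal{R}_j(t)\to\mathcal{R}(t)$ in norm.
The coefficients in \eqref{ode} are therefore uniformly bounded and converge strongly at each time.
The initial values converge by Lemma~\ref{lem:g}.
Dominated convergence and the Gronwall inequality show that $p_j$ converges in $C(J;L^2)$.
By \eqref{formula}, each Fourier coefficient of $\mathcal{G}(e^{i\chi_j(t)}u_j(t))$ converges uniformly on $J$.

\medskip
\textbf{Step 3}: Convergence of the renormalized solutions.
By Lemma~\ref{lem:inj}, the map $u\mapsto(\ip{\mathcal{G}(u)}{e_k})_{k\in\Z}$ is a continuous injection of the compact set $\K$ into $\mathbf{C}^{\Z}$ with a product metric.
Its inverse is uniformly continuous.
Thus $e^{i\chi_j}u_j$ converges in $C(J;L^2)$.
By the invariance of $b$ and $\Theta$, the functions $b(u_j(t))$ and $\Theta(u_j(t))$ converge uniformly.
Proposition~\ref{prop:phase} then shows that $\chi_j(t)-\int_0^tc(u_j)\,dt'$ converges uniformly.
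Hence the solutions $v_j$ of \eqref{rinls} given by \eqref{uv} converge in $C(J;L^2)$.

Interlacing two approximating sequences shows that the limit depends only on $\phi$.
We call it $\Phi(\cdot,\phi)$.
If arbitrary $L^2$ data $\psi_j$ converge to $\phi$, then $J\subset I(\psi_j)$ for large $j$, and we can choose smooth $\phi_j$ with
\[ \|\phi_j-\psi_j\|+\|\Phi(\cdot,\phi_j)-\Phi(\cdot,\psi_j)\|_{C(J;L^2)}\leq1/j . \]
This proves that $\Phi$ is continuous on $\OO$.
Passing to the limit, we also obtain
\begin{equation}\label{density}
|\Phi(t,\phi)|^2\,dx/2\pi=d\nu(t,\phi),\qquad(t,\phi)\in\OO ,
\end{equation}
which includes conservation of mass.

\medskip
\textbf{Step 4}: Continuity in $H^s$.
Let $Q\subset L^2$ be compact with $J\times Q\subset\OO$.
Let $Q'$ consist of $Q$ and all Fourier partial sums of order at least $R$ of elements of $Q$.
Partial sums converge uniformly on $Q$, so $Q'$ is compact, and $J\times Q'\subset\OO$ if $R$ is large.
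Apply \eqref{env} with $\CC=J\times Q'$ and pass to the limit.
The same estimate then holds for $\Phi(t,\phi)$, uniformly on $J\times Q$.
If $Q$ is compact in $H^s$, it follows that $\Phi(J\times Q)$ is precompact in $H^s$.
Together with continuity in $L^2$, this gives continuity in $H^s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lwp2}]
Take $J,Q,Q'$ as in Step~4, and let $\K$ consist of the unimodular multiples of elements of $\Phi(J\times Q')$.
The first identity in \eqref{fn} extends by continuity to
\[ \mu_n(\Phi(t,\phi))-\mu_n(\phi)=-\int_0^t\ip{V_xf_n}{f_n}\big|_{u=\Phi(t',\phi)}\,dt' \]
for $n\leq-N$ and $(t,\phi)\in J\times Q$.
By Lemma~\ref{lem:sum}, the series
\begin{equation}\label{Delta}
\Delta(t,\phi):=2\sum_{n<0}\big[\mu_n(\Phi(t,\phi))-\mu_n(\phi)\big]
\end{equation}
converges absolutely and uniformly on $J\times Q$.
So $\Delta$ is continuous on $\OO$.
For smooth $\phi$, the solution of \eqref{inls} is
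\begin{equation}\label{uformula}
u(t)=e^{-itc(\phi)}\exp\Big(-i\int_0^t\Delta(t',\phi)\,dt'\Big)\Phi(t,\phi).
\end{equation}

(i) Suppose that $Q$ is compact in $X$.
Lemma~\ref{lem:g}~(iii) and the uniform convergence of \eqref{Delta} give, for $v=\Phi(t,\phi)$,
\[ \frac12\sum_{k\leq-2N'}|k||\hat v(k)|^2\leq\sum_{n\leq-N'}\tau_n(v)\leq3\sum_{n\leq-N'}\tau_n(\phi)+o(1) \]
as $N'\to\infty$, uniformly on $J\times Q$.
The right-hand side tends to zero uniformly.
Thus $\Phi(J\times Q)$ is precompact in $X$, and $\Phi$ is continuous in the topology of $X$.
Since $c$ is continuous on $X$, \eqref{uformula} is the required extension.

(ii) Apply Lemma~\ref{lem:g}~(iii) to the unimodular multiples of $\{\phi_j\}_j\cup\{\phi\}$.
Since $\PP(\phi)=\infty$, Fatou's lemma gives $c(\phi_j)/\beta\to+\infty$.
By \eqref{uformula}, $e^{itc(\phi_j)}u_j(t)$ converges in $C(J;L^2)$.
The Riemann--Lebesgue lemma now shows that $u_j\rightharpoonup0$ in $L^2(J\times\T)$.
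A limit in $C([0,T];\mathcal{D}')$ would therefore vanish near $t=0$, although its initial value is $\phi\neq0$.
This also proves the second assertion of Theorem~\ref{thm:orig}.

(iii) Choose $1/4<s'<s$.
Multiplication is bounded from $H^s\times H^{1/2}$ to $H^{s'}$.
On a compact subset of $H^s$ we thus have, for $n<0$,
\[ \varepsilon_n(u)\lesssim\big\|\Pi_n\bar u(1+|D|)^{-1/2}\big\|_{L^2\to L^2}^2\lesssim|n|^{-2s'},\qquad\tau_n(u)\lesssim|n|^{-2s}. \]
By \eqref{mutau}, the series $2\sum_{n<0}(\mu_n-\beta\tau_n)$ converges uniformly on that set.
Hence $c-2\beta\PP$ extends continuously to $H^s$.
The required map is $\Phi(t,\phi)$ multiplied by $\exp\big(-i\int_0^t(c-2\beta\PP)(\Phi(t',\phi))\,dt'\big)$.
\end{proof}

\section{Global solvability}\label{sec:global}

The measure $\nu(t,\phi)$ is defined for all times, and the solution continues until an atom appears.
It remains to find the possible masses of atoms.

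\begin{prop}\label{prop:atom}
For every $(t,\phi)\in\R\times L^2$, the mass $m$ of any atom of $\nu(t,\phi)$ satisfies $\beta m=-1$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:gwp}]
The total mass of $\nu$ is $\|\phi\|^2$.
If $\beta\|\phi\|^2>-1$, Proposition~\ref{prop:atom} excludes atoms, so $I(\phi)=\R$.

Let $T$ be a finite endpoint of $I(\phi)$.
Since $\Omega$ is open, $\nu(T,\phi)$ has an atom.
By \eqref{density}, this measure is the weak limit of $|\Phi(t,\phi)|^2dx/2\pi$ as $t\to T$.
In particular, the solution has no continuous $L^2$ extension to $T$, so $I(\phi)$ is maximal.
Proposition~\ref{prop:atom} gives the masses of the atoms.
The solutions in Corollary~\ref{cor:lwp2} have the same modulus as $\Phi$, so these conclusions hold for them too.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:atom}]
For $|z|<1$, let
\[ \Psi(z):=\sum_{k\geq1}m_kz^k=\int\frac{ze^{ix}}{1-ze^{ix}}\,d\nu(x). \]
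By \eqref{delta},
\[ z\Psi'(z)+\beta\Psi(z)^2=\sum_{k\geq1}k\delta_kz^k=o\big((1-|z|)^{-2}\big)\qquad(|z|\to1). \]
Let $m=\nu(\{x_0\})>0$ and $z=re^{-ix_0}$.
By dominated convergence, both $(1-r)\Psi(z)$ and $(1-r)^2z\Psi'(z)$ tend to $m$ as $r\uparrow1$.
Hence $m+\beta m^2=0$.
\end{proof}

\appendix

\section{The Lax identities}\label{sec:app}

We verify \eqref{lax}.
For the second identity, note that $(D+1)\Pi_1=(D+1)\Pi$.
Therefore
\[ S^{-1}AS=(D+1)^2+2\beta u(D+1)\Pi\bar u+V=A+2L_u+1 . \]

For the first identity, write $\rho=|u|^2$ and $A_0=A-V$.
Let $f^{(j)}$ denote multiplication by the function $D^jf$.
The Leibniz rule gives
\begin{gather*}
[D^2,u\Pi\bar u]-2[D,uD\Pi\bar u]=u^{(2)}\Pi\bar u-u\Pi(\bar u)^{(2)},\\
[uD\Pi\bar u,u\Pi\bar u]=u\Pi\rho^{(1)}\Pi\bar u .
\end{gather*}
Let $\zeta$ be the function $2\beta D\Pi(\rho)$.
It has only positive frequencies, and $\zeta-\bar\zeta=2\beta\rho^{(1)}$.
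Thus, as operators, $\zeta\Pi-\Pi\bar\zeta=\Pi(\zeta-\bar\zeta)\Pi=2\beta\Pi\rho^{(1)}\Pi$.
Combining these identities, we find
\[ [A_0,L_u]=\beta\big(u^{(2)}+\zeta u\big)\Pi\bar u-\beta u\Pi\,\overline{\big(u^{(2)}+\zeta u\big)} . \]
By \eqref{inls2}, $\partial_tu=-i(u^{(2)}+\zeta u+Vu)$.
Since $V$ is real, it follows that
\[ \partial_tL_u=-i[A_0,L_u]-i[V,L_u-D]=-i[A,L_u]-V_x . \]
For $u\in C(J;H^4)$ these computations are valid on smooth functions.
By density, the identities hold as sesquilinear forms on $H^2$.

\end{document}
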